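# POLYNOMIAL SUPERCONCENTRATION ON RANDOM REGULAR GRAPHS

Claude

*Autonomous unpublished manuscript*

We prove that, for every fixed $d\ge3$, the independence number, the maximum cut and the minimum bisection of a random $d$-regular graph on $n$ vertices have variance $O(n^{49/50})$. Their fluctuation exponents are therefore strictly less than $1/2$. A power saving also holds for the free energy of every finite spin system with positive pair interactions, at every temperature. The main tool is a trace norm inequality for symmetric functions of independent random variables, which we apply to the edges at a single vertex.

**1. Introduction.** A graph parameter that changes little when one edge is added is concentrated on the random $d$-regular graph $\mathcal G_{n,d}$. If $F$ is such a parameter, then exposing the edges one at a time gives

$$\operatorname{Var}F(\mathcal G_{n,d})\le Cn;\tag{1.1}$$

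see Wormald [16]. This is the order of concentration used in the study of independent sets, extremal cuts and partition functions by Bayati, Gamarnik and Tetali [2], Salez [13], and Dembo, Montanari and Sen [8].

Almost all vertices of $\mathcal G_{n,d}$ have the same local neighborhood, and (1.1) is expected to be far from the truth. Ding, Sly and Sun [9] proved that the independence number has bounded fluctuations when $d$ exceeds a large constant. They ask what happens for small degrees, where the one-step replica symmetry breaking behind their proof is believed to fail. For the minimum bisection, simulations of Boettcher [4] indicate a standard deviation between $n^{1/6}$ and $n^{1/4}$. To our knowledge, the exponent in (1.1) has not been lowered for the independence number at small degrees, or for the extremal cuts at any degree $d\ge3$.

Here we lower it for all degrees. For example, if $F$ is the independence number, the maximum cut or the minimum bisection, we show that

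$$\operatorname{Var}F(\mathcal G_{n,d})\le C_d\,n^{49/50}.\tag{1.2}$$

The proof needs no information about the structure of optimal solutions. It does not identify the true exponent.

Improvements of this kind are called *superconcentration* by Chatterjee [6]. The best known general technique is hypercontractivity, as in Talagrand [14] and Benjamini, Kalai and Schramm [3], and it typically gains a logarithmic factor. We follow [6] in writing the variance as an integral, over the strength of a perturbation, of a correlation between the original and the perturbed system. For diluted spin glasses of large connectivity, decorrelation under perturbation was studied by Chen and Panchenko [7]. Our estimate of the correlation uses the cavity idea of removing and reattaching a vertex (see Mézard and Parisi [11]), together with the *fidelity* of positive semidefinite matrices (Uhlmann [15], Alberti [1]).

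In Section 2 we state the general result and express the variance through matrices of martingale increments. In Section 3 these matrices are shown to be close to matrices of low rank. Section 4 contains the trace norm inequality, and in Section 5 it is applied at one vertex. The proof is completed in Section 6. In Section 7 we check the hypothesis for independent sets, cuts and spin systems.

**2. Parameters with factorable increments.** Graphs may have loops and multiple edges. Let $F$ be a real function of graphs on $\{1,\ldots,n\}$ that is invariant under relabeling of the vertices. As in Salez [13], we consider its increments

$$\Delta_H(v,w)=F(H+vw)-F(H),$$

where $v=w$ is allowed. We assume that there are constants $K\ge1$ and $b\ge0$ with the following property. For every graph $H$ and every $\kappa\in(0,1]$, there are vectors $\alpha_v,\beta_w$ in a Hilbert space such that, for all $v,w$,

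$$|\Delta_H(v,w)|\le1,\qquad |\Delta_H(v,w)-\langle\alpha_v,\beta_w\rangle|\le\kappa,\qquad \|\alpha_v\|\le1,\qquad \|\beta_w\|\le K\kappa^{-b}.\tag{2.1}$$

For the parameters in (1.2) the factorization is exact, and $b=0$.

THEOREM 2.1. *Let $d\ge3$, let $dn$ be even, and assume that $F$ satisfies (2.1). If $\mathcal G_{n,d}$ is a uniform simple $d$-regular graph, or is drawn from the configuration model, then*

$$\operatorname{Var}F(\mathcal G_{n,d})\le C\,n^{1-1/(50(1+b))},$$

*where $C$ depends only on $d$, $K$ and $b$.*

The configuration model is simple with probability bounded away from zero, and it is then uniform (Bollobás [5]). So it suffices to treat the configuration model. We take $n$ large. All constants, written $C$ or implicit in $O(\cdot)$, depend only on $d,K,b$. The trace, Frobenius and operator norms of a matrix are denoted by $\|\cdot\|_1$, $\|\cdot\|_2$ and $\|\cdot\|_{\rm op}$.

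There are $N=dn$ half-edges, $d$ at each vertex. Fix

$$\eta=N^{-1/12},\qquad p=\eta^7,\qquad q=\lceil16\eta^{-2}\rceil,\qquad \kappa=\eta^{1/(2+2b)},$$

and let $m$ be the least even integer with $m\ge N^{3/4}=\eta^{-9}$.

A *pairing* $G$ is a set of disjoint pairs of half-edges, which we also regard as a graph. Its set of free (unpaired) half-edges is $U(G)$, and $G$ is *complete* if $U(G)$ is empty. Let $M$ be a uniform complete pairing. Obtain $M^-$ by deleting each pair of $M$ independently with probability $p$, and set

$$f(M)=\mathbf E[F(M^-)\mid M].$$

Then $|f-F|\le pN/2$, so

$$\operatorname{Var}F(M)\le2\operatorname{Var}f(M)+N^{5/6}.\tag{2.2}$$

A *switching* replaces two pairs by two other pairs on the same four half-edges. It changes $f$ by at most $4$.

For a pairing $G$ and distinct $i,j\in U(G)$, define

$$\Phi(G)=\mathbf E[f(M)\mid G\subset M],\qquad D_G(i,j)=\Phi(G+ij)-\Phi(G),$$

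and put $D_G(i,i)=0$. The matrix $D_G$ is symmetric and its rows sum to zero.

Let $M^{ij}$ be obtained from $M$ by the switching that creates the pair $ij$, with $M^{ij}=M$ if this pair is already present. If $M$ is a uniform completion of $G$, then $M^{ij}$ is a uniform completion of $G+ij$. Hence

$$D_G(i,j)=\mathbf E[f(M^{ij})-f(M)\mid G\subset M],\qquad |D_G(i,j)|\le4.\tag{2.3}$$

Let $\nu(G)$ be the average of $D_G(i,j)^2$ over distinct $i,j\in U(G)$. Exposing the pairs of $M$ in random order gives

$$\operatorname{Var}f(M)=\sum_{l=0}^{N/2-1}\mathbf E\,\nu(G_l),\tag{2.4}$$

where $G_l$ is a uniform pairing with $l$ pairs.

We need two elementary lemmas. For a symmetric matrix $B$ and a set $R$ of indices, write $\overline B(R)$ for the average of $B(i,j)$ over distinct $i,j\in R$.

LEMMA 2.1. *Let $R$ be a uniform $r$-element subset of a set of size $u\ge4$, where $r\ge2$.*

(i) *If $\psi(R)$ changes by at most $a$ when one element of $R$ is replaced, then $\operatorname{Var}\psi(R)\le a^2r$.*

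(ii) *Let $B$ be a symmetric $u\times u$ matrix with zero diagonal, with $\|B\|_2\le4u$, and with row sums at most $\sigma$ in absolute value. Then $\mathbf E\,\overline B(R)^2\le C(r^{-2}+\sigma^2u^{-2})$.*

PROOF. For (i), expose the elements of $R$ one by one. The completions corresponding to two values of the next element can be coupled by transposing these values. Thus every martingale increment is at most $a$ in absolute value.

For (ii), let $\sigma_i$ be the row sums and put $Q=\|B\|_2^2$. Let $p_l\le(r/u)^l$ be the probability that $R$ contains $l$ given elements. Sorting terms by the number of distinct indices gives

$$\mathbf E\Big(\sum_{i,j\in R}B(i,j)\Big)^2=p_4\Big(\Big(\sum_i\sigma_i\Big)^2-4\sum_i\sigma_i^2+2Q\Big)+4p_3\Big(\sum_i\sigma_i^2-Q\Big)+2p_2Q.$$

This is at most $C(r^4\sigma^2u^{-2}+r^2)$. Now divide by $r^2(r-1)^2$. □

LEMMA 2.2. *Suppose that $u=|U(G)|\ge6$, and let $j,c\in U(G)$ be distinct. If $e$ is a uniform pair of elements of $U(G)\setminus\{j,c\}$, then*

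$$\mathbf E\big(D_{G+e}(j,c)-D_G(j,c)\big)^2\le C/u.$$

PROOF. Let $M$ be a uniform completion of $G$, and let $W=f(M^{jc})-f(M)$. For every pair $e$ in $U(G)$, put $a(e)=\mathbf E[W\mid e\in M]-\mathbf EW$. By (2.3), this is the difference in the statement whenever $e$ avoids $j$ and $c$.

The sum of $a(e)$ over the pairs containing a given half-edge is zero. Consequently, the sum of $a(e')$ over the pairs $e'$ disjoint from $e$ equals $a(e)$. With $T=\sum_{e\in M\setminus G}a(e)$ and $Q=\sum_ea(e)^2$, we obtain

$$\operatorname{Cov}(W,T)=\frac Q{u-1},\qquad \operatorname{Var}T=\frac Q{u-1}+\frac Q{(u-1)(u-3)}\le\frac{2Q}{u-1}.$$

Since $|W|\le4$, the Cauchy–Schwarz inequality gives $Q\le32(u-1)$. Dividing by $\binom{u-2}2$ proves the lemma. □

**3. Approximation by matrices of low rank.** This is the only section that uses the factorization in (2.1). The random deletions in the definition of $f$ provide a set of free half-edges on which the factorization can be tested.

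PROPOSITION 3.1. *Let $G$ be a pairing with $u=|U(G)|\ge m$. Then $D_G=L+B$, where $L$ and $B$ are symmetric and*

$$\operatorname{rank}L\le q,\qquad \|B\|_2^2\le C\kappa u^2,\qquad \max_{i,j}|B(i,j)|\le20/\eta.$$

PROOF. Write $D=D_G$. Let $L$ be the part of the spectral decomposition of $D$ with eigenvalues of modulus greater than $\eta u$, and let $B=D-L$. Since $\|D\|_2\le4u$, the rank of $L$ is at most $q$.

In the positive semidefinite order, $B^2\le D^2$ and $|L|\le D^2/(\eta u)$, where $|L|=(L^2)^{1/2}$. The diagonal entries of $D^2$ are at most $16u$. Therefore

$$\sum_jB(i,j)^2\le16u,\qquad |L(i,j)|\le16/\eta,\qquad |B(i,j)|\le20/\eta.\tag{3.1}$$

The rows of $B$ sum to zero, because constant vectors lie in the kernel of $D$. Let $B_0$ be $B$ with its diagonal set to zero. The row sums of $B_0$ are at most $20/\eta$ in absolute value, and $\|B_0\|_{\rm op}\le C\eta u$.

Let $M$ be a uniform completion of $G$, and let $e$ be a uniform pair of $M\setminus G$, chosen independently of the deletions. Since $BL=0$ and $D$ has zero diagonal and zero row sums,

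$$\frac{\|B\|_2^2}{u(u-1)}=\mathbf E[B(e)D(e)]=\operatorname{Cov}\big(B(e),F(M^-)\big).\tag{3.2}$$

Put $H=M^-\setminus\{e\}$. Then

$$F(M^-)=F(H)+\chi\,\Delta_H(e),\tag{3.3}$$

where $\chi=\mathbf 1_{e\in M^-}$ is independent of $(H,e)$.

Let $R=U(G)\cap U(H)$ and $r=|R|$. The law of $(H,e)$ is invariant under permutations of $U(G)$. Hence, given $H$, the pair $e$ is uniform in $R$. Also, given $\mathcal C=(H\cap G,r)$, the set $R$ is a uniform $r$-element subset of $U(G)$. Finally, $r/2-1$ is binomial with parameters $u/2-1$ and $p$, so

$$\mathbf E\,r^{-1}\le(up)^{-1}\le\eta^2.\tag{3.4}$$

We treat the two terms of (3.3) in turn. The function $\psi(R)=\mathbf E[F(H)\mid\mathcal C,R]$ changes by at most $2$ when one element of $R$ is replaced, since the corresponding transposition moves one edge of $H$. The pair $e$ is independent of $\mathcal C$. By Lemma 2.1 and (3.4),

$$|\operatorname{Cov}(B(e),F(H))|=\big|\mathbf E\operatorname{Cov}\big(\overline{B_0}(R),\psi(R)\mid\mathcal C\big)\big|\le C\,\mathbf E\Big[\sqrt r\Big(\frac1r+\frac1{\eta u}\Big)\Big]\le C\eta.\tag{3.5}$$

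For the second term, let $B_R$ be the restriction of $B_0$ to $R\times R$. Apply (2.1) to $H$, and give each half-edge the vectors of its vertex. Then

$$\Big|\sum_{i,j\in R}B_R(i,j)\langle\alpha_i,\beta_j\rangle\Big|\le K\kappa^{-b}\,r\,\|B_R\|_{\rm op}.$$

As $\mathbf E|B(e)|\le C$ and $|\mathbf EB(e)|\le C/(\eta u)\le C\eta$, it follows that

$$|\operatorname{Cov}(B(e),\chi\Delta_H(e))|\le C\eta+C\kappa+C\kappa^{-b}\,\mathbf E\big[\|B_R\|_{\rm op}/r\big].\tag{3.6}$$

We bound the operator norm by the trace of the fourth power. In the expansion of $\operatorname{tr}B_0^4$ over closed walks, every term with a repeated index is nonnegative. The terms with four distinct indices therefore sum to at most

$$\operatorname{tr}B_0^4\le\|B_0\|_{\rm op}^2\|B_0\|_2^2\le C\eta^2u^4.$$

By (3.1), the terms with exactly three distinct indices sum to at most $Cu^3$, and those with exactly two sum to at most $Cu^2/\eta^2$. Thus

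$$\mathbf E\big[\|B_R\|_{\rm op}^4/r^4\mid r\big]\le C\big(\eta^2+r^{-1}+\eta^{-2}r^{-2}\big).$$

Jensen's inequality and (3.4) give $\mathbf E[\|B_R\|_{\rm op}/r]\le C\eta^{1/2}$. Since $\kappa^{-b}\eta^{1/2}=\kappa$, the claim follows from (3.2), (3.5) and (3.6). □

**4. A trace norm inequality for symmetric functions.** Let $V$ be a finite set and let $g,g':V^d\to\mathbb R$ be symmetric functions. Let $y=(y_1,\ldots,y_{d-1})$ have independent uniform coordinates in $V$. Independently of $y$, let $S\subset\{1,\ldots,d-1\}$ contain each index independently with probability $1-s$.

Define random vectors in $\mathbb R^V$ by

$$\xi=P\,g(y,\cdot),\qquad \xi'=P\,\mathbf E[g'(y,\cdot)\mid S,y_S],\tag{4.1}$$

where $P$ subtracts from a vector the mean of its coordinates. Let $\rho$ and $\rho'$ be the covariance matrices of $\xi$ and $\xi'$, and let $\gamma=\mathbf E(\xi-\mathbf E\xi)(\xi'-\mathbf E\xi')^{\mathsf T}$.

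PROPOSITION 4.1. *With this notation,*

$$\|\gamma\|_1\le\sqrt{1-s}\,\big\|\sqrt\rho\sqrt{\rho'}\big\|_1.$$

The norm on the right is the fidelity of $\rho$ and $\rho'$. The inequality may be viewed as a consequence of Uhlmann's theorem [15] and the monotonicity of fidelity under partial traces. We give a direct proof, whose last step is Alberti's variational formula [1].

PROOF. Use Hoeffding's decomposition [10],

$$g(y_1,\ldots,y_d)=\sum_{I\subset\{1,\ldots,d\}}g_{|I|}(y_I),$$

in which each $g_l$ is symmetric and has mean zero in each variable. Decompose $g'$ in the same way. Then

$$(\xi-\mathbf E\xi)(c)=\sum_{\varnothing\ne I\subset\{1,\ldots,d-1\}}g_{|I|+1}(y_I,c),\qquad (\xi'-\mathbf E\xi')(c)=\sum_{\varnothing\ne I\subset S}g'_{|I|+1}(y_I,c).$$

For functions $h,h'$ on $V^{l+1}$, let $[h,h']$ be the matrix with entries $\mathbf E\,h(y_1,\ldots,y_l,c)\,h'(y_1,\ldots,y_l,c')$. Put $a_l=\binom{d-1}l$. By orthogonality,

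$$\rho=\sum_{l=1}^{d-1}a_l[g_{l+1},g_{l+1}],\qquad \rho'=\sum_{l=1}^{d-1}a_l(1-s)^l[g'_{l+1},g'_{l+1}],\qquad \gamma=\sum_{l=1}^{d-1}a_l(1-s)^l[g_{l+1},g'_{l+1}].$$

The inner product $\langle h,h'\rangle=\operatorname{tr}[h,h']$ is a multiple of the standard one, so it treats all $l+1$ variables alike. For a matrix $Z$, write $Z_{(a)}$ for its action on the $a$th variable.

Let $O$ be orthogonal and let $Z$ be positive definite. If $l\ge1$, then $O_{(l+1)}$ commutes with $Z_{(1)}$. For symmetric $h$ and $h'$ we get

$$\operatorname{tr}(O^{\mathsf T}[h,h'])=\big\langle Z^{1/2}_{(1)}h,\;O_{(l+1)}Z^{-1/2}_{(1)}h'\big\rangle\le\big(\operatorname{tr}Z[h,h]\big)^{1/2}\big(\operatorname{tr}Z^{-1}[h',h']\big)^{1/2}.$$

In the last step, symmetry was used to move $Z$ from the first variable to the last. Now sum over $l$, use $(1-s)^l\le\sqrt{1-s}\,(1-s)^{l/2}$ and the Cauchy–Schwarz inequality, and maximize over $O$. This gives

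$$\|\gamma\|_1\le\sqrt{1-s}\,(\operatorname{tr}Z\rho)^{1/2}(\operatorname{tr}Z^{-1}\rho')^{1/2}.$$

For $\varepsilon>0$, put $\rho_\varepsilon=\rho+\varepsilon I$ and $\rho'_\varepsilon=\rho'+\varepsilon I$, and choose

$$Z=\rho_\varepsilon^{-1/2}\big(\rho_\varepsilon^{1/2}\rho'_\varepsilon\rho_\varepsilon^{1/2}\big)^{1/2}\rho_\varepsilon^{-1/2}.$$

Both $\operatorname{tr}Z\rho_\varepsilon$ and $\operatorname{tr}Z^{-1}\rho'_\varepsilon$ equal $\|\sqrt{\rho_\varepsilon}\sqrt{\rho'_\varepsilon}\|_1$. Letting $\varepsilon\to0$ completes the proof. □

**5. Resampling the edges at one vertex.** Fix $s\in(0,1]$. All estimates below are uniform in $s$.

Let $G$ be a uniform pairing with $k=(N-m)/2$ pairs, so that $U=U(G)$ has $m$ elements. Obtain $G'\subset G$ by retaining each pair independently with probability $1-s$. The law of $(G,G')$ is invariant under all permutations of the half-edges. In particular, given $G'$, the set $U$ is a uniform $m$-element subset of $U(G')$.

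For $i\in U$, define $x_i,x_i'\in\mathbb R^N$ by

$$x_i(c)=D_G(i,c)/\sqrt m,\qquad x'_i(c)=D_{G'}(i,c)/\sqrt m\qquad(c\in U),$$

with all other coordinates zero. Let $A$ and $A'$ be the $N\times N$ matrices that agree with $D_G/m$ and $D_{G'}/m$ on $U\times U$ and vanish elsewhere. The norms $\|x_i\|$, $\|x_i'\|$, $\|A\|_2$ and $\|A'\|_2$ are at most $4$.

We collect the rows and their products in a single Euclidean vector,

$$X_i=\big(x_i,\;x_i',\;x_ix_i^{\mathsf T},\;x_ix_i'^{\mathsf T},\;x_i'x_i'^{\mathsf T}\big).$$

It is a bounded Lipschitz function of $(x_i,x_i')$, and its average over $i\in U$ is

$$\overline X=\big(0,\;\overline{x'},\;A^2,\;AA',\;A'^2\big).$$

The second component is small. Indeed, given $G'$ and the event $c\in U$, the sum $\sum_{i\in U}D_{G'}(i,c)$ has mean zero, and its variance is $O(m)$ by Lemma 2.1(i). Hence

$$\mathbf E\|\overline{x'}\|^2\le C/m.\tag{5.1}$$

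Let $i$ be uniform in $U$ and let $v$ be its vertex. Call $i$ *good* if the other $d-1$ half-edges at $v$ are paired in $G$ with half-edges at other vertices. This fails with probability $O(m/N)=O(\eta^3)$. Write $\mathbf E^*$ for expectation conditional on $i$ being good.

Let $G_\circ$ and $G'_\circ$ be obtained from $G$ and $G'$ by removing the pairs that touch $v$. Let $\mathcal A$ be the $\sigma$-field generated by $(i,G_\circ,G'_\circ)$. The next lemma says that resampling the edges at $v$ reproduces the average over all rows.

LEMMA 5.1. *If $Y=\mathbf E^*[X_i\mid\mathcal A]$, then $\mathbf E^*\|Y-\overline X\|^2\le C\eta^3$.*

PROOF. Put $Y=0$ when $i$ is not good. Let $j$ be a second, independent uniform element of $U$, with vertex $w$. Then

$$\mathbf E\|Y-\overline X\|^2=\mathbf E\|Y\|^2-2\mathbf E\langle Y,X_j\rangle+\mathbf E\langle X_i,X_j\rangle.\tag{5.2}$$

We show that the three expectations on the right agree up to $O(\eta^3)$.

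For $e\in G$, define $X_j^e$ in the same way as $X_j$, but from the pairings $G\setminus\{e\}$ and $G'\setminus\{e\}$. We keep the normalization $\sqrt m$ and use the columns $U\cup e$.

If $e$ is uniform in $G$, then $\mathbf E\|X_j-X_j^e\|^2\le C/m$. To see this, note first that the two extra columns contribute $O(1/m)$. Next take $c$ uniform in $U\setminus\{j\}$. Given $G\setminus\{e\}$, $j$ and $c$, the pair $e$ is uniform among the other free half-edges, so Lemma 2.2 applies. The same argument applies to $G'$ on the event $e\in G'$, and off this event $G'$ is unchanged.

A given pair touches the vertex of $i$ for at most $2d$ values of $i$. Therefore

$$\mathbf E\sum_{e\in G:\ e\text{ touches }v}\|X_j-X_j^e\|^2\le CN/m^2\le C\eta^6.\tag{5.3}$$

Let $\mathcal E$ be the event that $v\ne w$ and that all half-edges at $v$ and $w$, other than $i$ and $j$, are paired with half-edges outside $\{v,w\}$. Its complement has probability $O(\eta^3)$. For the rest of the proof we condition on $\mathcal E$. This changes each term of (5.2) by $O(\eta^3)$ and preserves (5.3).

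Let $\mathcal B$ be generated by $i$, $j$ and the pairs of $G$ and of $G'$ that touch neither $v$ nor $w$. Let $y$ list the $d-1$ partners of the paired half-edges at $v$, each with the indicator that its pair is retained in $G'$. Let $z$ be the corresponding list at $w$.

Given $\mathcal B$, the partners are sampled without replacement from $m+2d-4$ half-edges, and the indicators are independent. Further conditioning on $z$ thus changes the law of $y$ by $O(1/m)$ in total variation.

We claim that

$$\mathbf E\big\|X_j-\mathbf E[X_j\mid\mathcal B,z]\big\|^2\le C\eta^6,\qquad \mathbf E\big\|X_i-\mathbf E[X_i\mid\mathcal B,y]\big\|^2\le C\eta^6.\tag{5.4}$$

By symmetry it suffices to prove the first bound. Given $(\mathcal B,z)$, let $\widetilde y$ be an independent copy of $y$. With probability $1-O(1/m)$, the partners in $y$ and $\widetilde y$ are all distinct. Condition on this event, and pass from $y$ to $\widetilde y$ one entry at a time. Each intermediate list has the law of $y$. Two consecutive lists give the same pairings once the pair $e$ at the changed entry is removed, and hence the same $X_j^e$. By (5.3), replacing $y$ with $\widetilde y$ changes $X_j$ by $O(\eta^3)$ in $L^2$. This proves (5.4).

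Put $Z_i=\mathbf E[X_i\mid\mathcal B]$ and $Z_j=\mathbf E[X_j\mid\mathcal B]$. Exchange the half-edges at $v$ with those at $w$, sending $i$ to $j$. This preserves the conditional law given $\mathcal B$. It also preserves $\Phi$, because $F$ is invariant under relabeling. The only elements of $U$ that it moves are $i$ and $j$, so

$$\|Z_i-Z_j\|\le Cm^{-1/2}.$$

By (5.4) and the near independence of $y$ and $z$,

$$\mathbf E\langle X_i,X_j\rangle=\mathbf E\langle Z_i,Z_j\rangle+O(\eta^3)=\mathbf E\|Z_i\|^2+O(\eta^3).$$

Finally, $Y$ differs from $\mathbf E[X_i\mid\mathcal B,z]$ by $O(1/m)$, since the only difference is that $j$ is an allowed partner in the average defining $Y$. Using (5.4) and near independence again, we find that $\mathbf E\|Y-Z_i\|^2\le C\eta^6$. Hence $\mathbf E\|Y\|^2$ and $\mathbf E\langle Y,X_j\rangle$ also equal $\mathbf E\|Z_i\|^2+O(\eta^3)$. □

We can now transfer Proposition 4.1 to the matrices $A$ and $A'$.

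LEMMA 5.2. *On the event that $i$ is good, there are random matrices $\rho,\rho',\gamma$ with the following properties. The matrices $\rho$ and $\rho'$ are positive semidefinite with trace at most $C$, and*

$$\|\gamma\|_1\le\sqrt{1-s}\,\big\|\sqrt\rho\sqrt{\rho'}\big\|_1,\tag{5.5}$$

$$\mathbf E^*\big(\|\rho-A^2\|_2^2+\|\rho'-A'^2\|_2^2+\|\gamma-AA'\|_2^2\big)\le C\eta^3,\tag{5.6}$$

$$\mathbf E^*\operatorname{tr}(\rho-A^2)\le C\eta^3,\qquad \mathbf E^*\operatorname{tr}(\rho'-A'^2)\le C\eta^3.\tag{5.7}$$

PROOF. Let $h_1,\ldots,h_{d-1},h_d=i$ be the half-edges at $v$. Let $V$ and $V'$ be the sets of free half-edges of $G_\circ$ and $G'_\circ$ that are not at $v$. Then $V\subset V'$ and $|V|=m+d-2$. For distinct $y_1,\ldots,y_d\in V$, put

$$g(y_1,\ldots,y_d)=\frac{\Phi(G_\circ+h_1y_1+\cdots+h_dy_d)-\Phi(G_\circ)}{\sqrt m},$$

and put $g=0$ if two arguments coincide. Define $g'$ on $(V')^d$ in the same way from $G'_\circ$.

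Both functions are bounded by $4d/\sqrt m$. They are symmetric, because permuting the half-edges at $v$ does not change the graph. Let $\rho,\rho',\gamma$ be the matrices of Section 4 for $g$ and the restriction of $g'$ to $V^d$, extended by zero. The traces of $\rho$ and $\rho'$ are bounded, and (5.5) is Proposition 4.1.

Let $y_1,\ldots,y_{d-1}$ now be the actual partners of $h_1,\ldots,h_{d-1}$ in $G$, and let $S$ index those of the $d-1$ pairs that are retained in $G'$. Given $\mathcal A$, the law of $(y,S)$ is within $O(1/m)$ in total variation of the law used in Section 4. Evaluate the functions $\xi,\xi'$ of (4.1) at this $(y,S)$. We claim that

$$\mathbf E^*\big(\|x_i-\xi\|^2+\|x_i'-\xi'\|^2\big)\le C/m.\tag{5.8}$$

Every coordinate of these vectors is $O(m^{-1/2})$, so we may ignore the coordinates $i,y_1,\ldots,y_{d-1}$. Let $c$ be uniform in the remaining set $U\setminus\{i\}=V\setminus\{y_1,\ldots,y_{d-1}\}$. The number $x_i(c)$ equals $g(y,c)$ minus the average of $g(y,\cdot)$ over this set. Thus $x_i(c)=\xi(c)+O(m^{-3/2})$.

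For the second vector, write

$$x_i'(c)=\frac{\Phi(G'+ic)-\Phi(G'_\circ)}{\sqrt m}-\frac{\Phi(G')-\Phi(G'_\circ)}{\sqrt m}.$$

Up to $O(m^{-3/2})$, the first term is the average of $g'$ with the arguments $y_S$ and $c$ fixed and the others ranging independently over $V'$. The second term is the same kind of average with only $y_S$ fixed. The error accounts for repeated arguments and for loops at $v$. Replacing $V'$ by $V$ in these two averages gives exactly $\xi'(c)$.

Given $i$, $G'_\circ$, $S$, $y_S$ and $c$, the rest of $V$ is a uniform subset of the rest of $V'$ of a fixed size. Each average over $V$ therefore has conditional mean within $O(m^{-3/2})$ of the corresponding average over $V'$. Its conditional variance is $O(m^{-2})$, by Lemma 2.1(i) with $a=O(m^{-3/2})$. Hence $\mathbf E^*(x_i'(c)-\xi'(c))^2\le Cm^{-2}$, which proves (5.8).

It follows that $\rho,\rho',\gamma$ differ from the conditional covariance and cross-covariance matrices of $x_i,x_i'$ given $\mathcal A$ by matrices whose trace norms have second moment $O(1/m)$. By Lemma 5.1 and (5.1), the conditional means of $x_i$ and $x_i'$ have mean square $O(\eta^3)$. By Lemma 5.1 again, the conditional second moment matrices approximate $A^2$, $A'^2$ and $AA'$ with mean square error $O(\eta^3)$. This gives (5.6).

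We also obtain $\mathbf E^*\operatorname{tr}\rho\le\mathbf E^*\|x_i\|^2+Cm^{-1/2}$. Now $\mathbf E\|x_i\|^2=\mathbf E\operatorname{tr}A^2$, and passing from $\mathbf E$ to $\mathbf E^*$ changes each side by $O(\eta^3)$. The same argument applies to $\rho'$, and (5.7) follows. □

**6. Decorrelation and the variance bound.** Since $A$ and $A'$ are symmetric, they differ from $|A|$ and $|A'|$ by orthogonal factors that commute with them. Hence

$$\big\|\,|A|\,|A'|\,\big\|_1=\|AA'\|_1.\tag{6.1}$$

If the approximations in Lemma 5.2 were exact, then (5.5) and (6.1) would force $AA'=0$. We use Proposition 3.1 to control the errors in trace norm.

PROPOSITION 6.1. *For every $s\in(0,1]$, we have $\mathbf E\|AA'\|_1\le C\sqrt\kappa/s$.*

PROOF. By Proposition 3.1, $A$ is within $C\sqrt\kappa$ in Frobenius norm of a matrix of rank at most $q$. The same holds for $A'$ in mean square. Indeed, restrict the decomposition $D_{G'}=L+B$ to the uniform random subset $U$ of $U(G')$. Then

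$$\mathbf E\sum_{j,c\in U}\frac{B(j,c)^2}{m^2}\le C\kappa+\frac C{\eta^2m}\le C\kappa.$$

So there are orthogonal projections $\Pi,\Pi'$ of rank at most $q$ such that $\tau=\|(I-\Pi)A\|_2$ and $\tau'=\|(I-\Pi')A'\|_2$ satisfy $\mathbf E^*(\tau^2+\tau'^2)\le C\kappa$.

From $AA'=\Pi\gamma+\Pi(AA'-\gamma)+(I-\Pi)AA'$ we get

$$\|AA'\|_1\le\|\gamma\|_1+\sqrt q\,\|AA'-\gamma\|_2+4\tau.$$

Since $\sqrt{q\eta^3}\le C\eta^{1/2}\le C\kappa$, the bound (5.6) gives

$$\mathbf E^*\|AA'\|_1\le\mathbf E^*\|\gamma\|_1+C\sqrt\kappa.\tag{6.2}$$

Next, $A^2-\rho\le A\Pi A+A(I-\Pi)A$. The first matrix on the right has rank at most $q$. The second is positive semidefinite with trace $\tau^2$. By Weyl's inequality, the positive eigenvalues of $A^2-\rho$, other than the $q$ largest, sum to at most $\tau^2$. Therefore

$$\|A^2-\rho\|_1=2\operatorname{tr}(A^2-\rho)_++\operatorname{tr}(\rho-A^2)\le2\sqrt q\,\|A^2-\rho\|_2+2\tau^2+\operatorname{tr}(\rho-A^2).$$

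By (5.6) and (5.7), $\mathbf E^*\|A^2-\rho\|_1\le C\kappa$. In the same way, $\mathbf E^*\|A'^2-\rho'\|_1\le C\kappa$.

The inequality of Powers and Størmer [12] states that $\|\sqrt{T_1}-\sqrt{T_2}\|_2^2\le\|T_1-T_2\|_1$ for positive semidefinite $T_1,T_2$. Combining it with (6.1) and the bound $\|T_1T_2\|_1\le\|T_1\|_2\|T_2\|_2$, we obtain

$$\begin{aligned}\mathbf E^*\big\|\sqrt\rho\sqrt{\rho'}\big\|_1&\le\mathbf E^*\|AA'\|_1+C\,\mathbf E^*\big(\|\sqrt\rho-|A|\|_2+\|\sqrt{\rho'}-|A'|\|_2\big)\\&\le\mathbf E^*\|AA'\|_1+C\sqrt\kappa.\end{aligned}$$

Together with (5.5) and (6.2), this yields

$$\big(1-\sqrt{1-s}\big)\,\mathbf E^*\|AA'\|_1\le C\sqrt\kappa.$$

The factor on the left is at least $s/2$, and removing the conditioning costs $O(\eta^3)$. □

PROOF OF THEOREM 2.1. Let $e$ be a uniform pair of elements of $U$. Then

$$\mathbf E[D_G(e)D_{G'}(e)]=\frac m{m-1}\,\mathbf E\operatorname{tr}(AA')\le C\sqrt\kappa/s.\tag{6.3}$$

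Decompose

$$D_G(e)=\big(\Phi(G+e)-\Phi(G')\big)-\big(\Phi(G)-\Phi(G')\big).$$

Given $G'$, the pair $e$ is uniform in $U(G')$. Given $G'$ and $e$, the pairing $G+e$ is a uniform extension of $G'+e$ to $k+1$ pairs. Thus the first bracket has conditional mean $D_{G'}(e)$, and it contributes $\mathbf E\,\nu(G')$ to the left side of (6.3).

Given $G'$, the expected product of the second bracket with $D_{G'}(e)$ is the covariance of $\overline{D_{G'}}(U)$ and $\psi(U)=\mathbf E[\Phi(G)\mid G',U]$. Transposing two half-edges changes a complete pairing by at most one switching. Hence $\psi$ changes by at most $4$ when one element of $U$ is replaced. By Lemma 2.1, with $\sigma=0$, the covariance is $O(m^{-1/2})$. We conclude that

$$\mathbf E\,\nu(G')\le\min\big(16,\;C\sqrt\kappa/s\big).$$

The number of pairs of $G'$ is binomial with parameters $k$ and $1-s$, and $G'$ is uniform given this number. For each $0\le l\le k$, the probability that $G'$ has $l$ pairs integrates over $s\in(0,1]$ to $1/(k+1)$. Therefore

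$$\sum_{l=0}^k\mathbf E\,\nu(G_l)\le(k+1)\int_0^1\min\big(16,\;C\sqrt\kappa/s\big)\,ds\le CN\sqrt\kappa\,\log N.$$

The remaining terms of (2.4) contribute at most $8m$. By (2.2),

$$\operatorname{Var}F(M)\le CN^{1-1/(48(1+b))}\log N+CN^{5/6},$$

which implies the theorem. □

REMARK (*Invariance*). Invariance under relabeling was used only in Lemma 5.1, and it cannot be dropped. The number of edges between two fixed halves of the vertex set has increment matrices of rank two, but its variance is of order $n$.

**7. Independent sets, cuts and spin systems.** It remains to verify (2.1). The first three examples prove (1.2). The increment matrices in the first two were also considered by Salez [13].

EXAMPLE (*Independence number*). A vertex with a loop belongs to no independent set. Let $Q$ be the intersection of all maximum independent sets of $H$. Adding $vw$ lowers the independence number by one if $v,w\in Q$, and leaves it unchanged otherwise. Thus

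$$\Delta_H(v,w)=-\mathbf 1_Q(v)\mathbf 1_Q(w),$$

and (2.1) holds with $K=1$ and $b=0$.

EXAMPLE (*Maximum cuts*). Write $v\sim w$ if no maximum cut of $H$ separates $v$ from $w$. This is an equivalence relation, and $\Delta_H(v,w)=1-\mathbf 1_{v\sim w}$. Choose orthonormal vectors $e_{[v]}$ indexed by its classes, and put

$$\alpha_v=(1,e_{[v]})/\sqrt2,\qquad \beta_w=\sqrt2\,(1,-e_{[w]}).$$

Then (2.1) holds with $K=2$ and $b=0$. The same argument applies to the maximum bisection and to maximum cuts into any fixed number of parts.

EXAMPLE (*Minimum bisection*). Adding $vw$ raises the minimum bisection by one if every optimal bisection separates $v$ from $w$, and leaves it unchanged otherwise. Let $\omega(v)$ be the vector of signs recording the side of $v$ in each optimal bisection. With orthonormal vectors indexed by sign vectors,

$$\Delta_H(v,w)=\langle e_{\omega(v)},e_{-\omega(w)}\rangle.$$

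So (2.1) holds with $K=1$ and $b=0$.

EXAMPLE (*Concave parameters*). Salez [13] calls $F$ concave if every $\Delta_H$ is negative semidefinite on the vectors with zero sum. Suppose that $F$ is concave and $|\Delta_H|\le1$. Fix a vertex $o$. The matrix

$$\Gamma(v,w)=\Delta_H(v,o)+\Delta_H(o,w)-\Delta_H(o,o)-\Delta_H(v,w)$$

is positive semidefinite, with diagonal entries at most $4$. It is therefore the Gram matrix of vectors $\zeta_v$ of norm at most $2$, and

$$\Delta_H(v,w)=\big\langle(\Delta_H(v,o),\,1,\,\zeta_v),\;(1,\,\Delta_H(o,w)-\Delta_H(o,o),\,-\zeta_w)\big\rangle.$$

After rescaling the vectors, (2.1) holds with $K=8$ and $b=0$.

Thus (1.2) holds for all these parameters. They include the log-partition function of the antiferromagnetic Potts model divided by the inverse temperature [13], and the constant in (1.2) does not depend on the temperature.

They also include the log-partition function of the hard-core model with fugacity $\lambda>0$, divided by $\log(1+\lambda)$. Before this division its increments are $-\sum_{l\ge1}\pi(v,w)^l/l$, where $\pi(v,w)\le\lambda/(1+\lambda)$ is the probability that both vertices are occupied. Every entrywise power of $\pi$ is positive semidefinite.

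EXAMPLE (*General spin systems*). Let $\Sigma$ be a finite set, let $h:\Sigma\to(0,\infty)$, and let $J:\Sigma^2\to(0,\infty)$ be symmetric. Consider

$$F(H)=\log\sum_{\sigma\in\Sigma^n}\ \prod_vh(\sigma_v)\prod_{vw\in H}J(\sigma_v,\sigma_w).$$

Multiplying $J$ by a constant does not affect the variance on $d$-regular graphs, so assume that $\max J=1$. If $\mu$ is the Gibbs measure of $H$, then

$$\Delta_H(v,w)=-\sum_{l\ge1}\frac{\Theta(v,w)^l}l,\qquad \Theta(v,w)=\mathbf E_\mu\big[1-J(\sigma_v,\sigma_w)\big]\in[0,1-\min J].$$

The number $\Theta(v,w)$ is the inner product in $L^2(\mu;\mathbb R^\Sigma)$ of $(\mathbf 1_{\sigma_v=a})_{a\in\Sigma}$ and $(1-J(a,\sigma_w))_{a\in\Sigma}$. These vectors have norms $1$ and at most $|\Sigma|^{1/2}$. Their tensor powers factor $\Theta(v,w)^l$, with norms $1$ and at most $|\Sigma|^{l/2}$.

Truncating the series after $O(\log(2/\kappa))$ terms leaves an error of at most $\kappa$. Taking direct sums of the factorizations, we find that a constant multiple of $F$ satisfies (2.1), with $K$ and $b$ depending only on $J$. Hence

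$$\operatorname{Var}F(\mathcal G_{n,d})\le Cn^{1-\varepsilon}$$

for some $\varepsilon=\varepsilon(J)>0$ and $C=C(d,J)$. No assumption is made on the sign or the strength of the interaction.
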